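\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}

\title{Finite Dehn fillings at maximal distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Boyer and Zhang proved that a one-cusped hyperbolic 3-manifold has at most five Dehn fillings with finite fundamental group, and that any two of them are at distance at most three. We determine when equality holds. Exactly two manifolds, $m003$ and $m011$, attain either bound; every other one has at most four finite fillings, at mutual distance at most two. We also show that, except on $m003$, a finite filling at distance two from a cyclic one is icosahedral. The proofs use a plane model of the character variety of small degree and a dilogarithm formula for the volume.
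\end{abstract}

\maketitle

\section{Introduction}\label{sectintro}

In 1971, Moser \cite{moser} classified the surgeries on torus knots, and infinitely many on each knot have finite fundamental group. Hyperbolic knots behave differently. Let $M$ be a \emph{hyperbolic knot manifold}, that is, a compact, connected, orientable 3-manifold with torus boundary whose interior has a complete hyperbolic metric of finite volume. Thurston \cite{thurston} showed that all but finitely many Dehn fillings\footnote{A \emph{slope} is a primitive class $\alpha\in H_1(\partial M)$, up to sign. The filling $M(\alpha)$ is obtained by attaching a solid torus with meridian $\alpha$. The \emph{distance} $\Delta(\alpha,\beta)$ is the absolute value of the intersection number.} $M(\alpha)$ are hyperbolic. Call $\alpha$ \emph{finite} if $\pi_1M(\alpha)$ is finite, and \emph{cyclic} if this group is finite and cyclic. One would like to know how many finite slopes there can be, how far apart they can lie, and which manifolds are extremal. We answer the last question.

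Culler, Gordon, Luecke and Shalen \cite{cgls} proved that two cyclic slopes are at distance at most 1. Boyer and Zhang \cite{bz1} proved that a cyclic slope and a finite slope are at distance at most 2, and they later settled the finite filling conjecture:

\begin{thm}[Boyer--Zhang \cite{bz2}]\label{thmbz}
A hyperbolic knot manifold has at most five finite slopes, and any two of them are at distance at most $3$.
\end{thm}

Both bounds are attained by the sister of the figure-eight knot exterior, which is $m003$ in the SnapPea census.

For knots in $S^3$, Heegaard Floer homology gives more. Correction terms were used by Greene \cite{greene} for cyclic surgeries, and by Doig \cite{doig} and Li and Ni \cite{lini} for the other finite surgeries. This line of work led to the theorem of Ni and Zhang \cite{nizhang} that a hyperbolic knot in $S^3$ has at most four finite slopes, counting the meridian, at mutual distance at most 2. Those arguments rely on one of the fillings being $S^3$. Outside $S^3$, the finite fillings have been tabulated for particular families, notably by Martelli and Petronio \cite{mp} and Dunfield \cite{census}. We prove:

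\begin{thm}\label{thmmain}
A hyperbolic knot manifold has two finite slopes at distance $3$ if and only if it is $m003$ or $m011$.
\end{thm}

The two fillings of $m003$ are both tetrahedral, with first homology of order 15. Those of $m011$ are octahedral and icosahedral, with first homology of order 22 and 17.

Among any five slopes, two agree in the projective line over $\mathbb{Z}/3$, and their distance is divisible by 3. So Theorems~\ref{thmbz} and~\ref{thmmain}, with Table~\ref{tableex} below, give:

\begin{cor}\label{corfour}
The only hyperbolic knot manifolds with five finite slopes are $m003$ and $m011$. Every other one has at most four finite slopes, and they are at mutual distance at most $2$.
\end{cor}

The slopes $\infty,17,18,19$ of the $(-2,3,7)$ pretzel knot show that this is sharp. Neither $m003$ nor $m011$ has an $S^3$ filling, so the corollary extends the two bounds of Ni and Zhang to knots in arbitrary closed orientable 3-manifolds, with exactly two exceptional exteriors. The method also applies at distance 2:

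\begin{thm}\label{thmtwo}
Suppose a hyperbolic knot manifold $M$ has a cyclic slope and a finite slope $\alpha$ at distance $2$. Then $M(\alpha)$ is icosahedral or $M=m003$.
\end{thm}

Like Boyer and Zhang \cite{bz2}, we constrain the A-polynomial curve of $M$. We write the curve in coordinates $x,y$ adapted to the two slopes, in which its equation has degree at most 4 in each variable. The candidates can then be listed by hand. Each one either violates the exactness of the volume form or another necessary condition, or determines the volume of $M$.

Several of these ideas have antecedents. Dunfield \cite{dunfield} used ratios of trace functions to determine the curve of a knot with a cyclic surgery. Our coordinates obey the same recurrence as the Ptolemy variables of a layered solid torus in the work of Howie, Mathews and Purcell \cite{hmp}. Exactness as a restriction on A-polynomials goes back to \cite{ccgls}; see also \cite{brd,gm}. We use no computer search, although we cite the computer-assisted classification of cusped manifolds of small volume.

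Section~\ref{sectexamples} recalls the elliptic manifolds and exhibits the two examples. Section~\ref{sectP} constructs the polynomial $P(x,y)$ and the volume formula. Theorems~\ref{thmtwo} and~\ref{thmmain} are proved in Section~\ref{sectresults}, and Section~\ref{sectconj} describes what remains at distance 2.

\section{Elliptic manifolds as Dehn fillings}\label{sectexamples}

\paragraph{\bf Elliptic manifolds.}
By geometrization, a closed orientable 3-manifold $Y$ with finite, non-cyclic fundamental group is Seifert fibered over $S^2(2,2,n)$, $S^2(2,3,3)$, $S^2(2,3,4)$ or $S^2(2,3,5)$. It is then called \emph{dihedral}, \emph{tetrahedral}, \emph{octahedral} or \emph{icosahedral}. The fiber is central, and the quotient of $\pi_1Y$ by it is a dihedral group, $A_4$, $S_4$ or $A_5$. If $Y$ is tetrahedral or icosahedral, $H_1(Y)$ has odd order. If $Y$ is octahedral, $H_1(Y)$ is cyclic of even order. See \cite{scott,doig}. We count the Klein four-group as dihedral.

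\begin{lem}\label{lemgroups}
Let $\pi_1Y$ be finite, and let $\pi_1Y\to PSL_2(\C)$ be a representation whose image is neither cyclic nor dihedral. Then $Y$ is tetrahedral, octahedral or icosahedral, and the image is $A_4$, $S_4$ or $A_5$ respectively. Up to conjugacy there is one such representation in the first two cases. In the third there are two, exchanged by $\sqrt5\mapsto-\sqrt5$.

An octahedral $Y$ has, up to conjugacy, one representation with dihedral image, and that image is $S_3$.
\end{lem}

\begin{proof}
The image is $A_4$, $S_4$ or $A_5$. These have trivial center, so the representation kills the fiber. None of them is a proper quotient of one of the base groups. The first two embed in $PSL_2(\C)$ in one way up to conjugacy, and $A_5$ embeds in two Galois conjugate ways. If $Y$ is octahedral, a dihedral quotient has cyclic abelianization and hence trivial center. It is therefore a quotient of $S_4$.
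\end{proof}

\paragraph{\bf Finite fillings.}
Let $N$ be the exterior of the alternating three-component chain link, with the slope conventions of Martelli and Petronio. By \cite[Section~1.1]{mp}, the manifolds $N(1,-4)=m003$ and $N(-3/2,-5)$ are hyperbolic and have the fillings in Table~\ref{tableex}. In each case the first and last slopes are at distance 3. By Theorem~\ref{thmbz} there are no further finite slopes, so the two manifolds are different. The second is $m011$; this will also follow from our proof.

\begin{table}[ht]
\[
\begin{array}{c|ccccc}
N(1,-4) & -2 & \infty & -1 & 0 & -1/2\\ \hline
\text{type} & \text{tetrahedral} & \text{cyclic} & \text{cyclic} & \text{cyclic} & \text{tetrahedral}\\
|H_1| & 15 & 5 & 10 & 5 & 15\\[10pt]
N(-3/2,-5) & -3 & -2 & \infty & -1 & 0\\ \hline
\text{type} & \text{octahedral} & \text{cyclic} & \text{cyclic} & \text{dihedral} & \text{icosahedral}\\
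|H_1| & 22 & 9 & 13 & 4 & 17
\end{array}
\]
\caption{The finite fillings of $m003$ and $m011$.}\label{tableex}
\end{table}

We will recognize these manifolds by their volumes. Let $v_3=1.0149\ldots$ be the volume of the regular ideal tetrahedron.

\begin{thm}[\cite{cm}; \cite{gmm,milley}]\label{thmsmall}
A hyperbolic knot manifold has volume at least $2v_3$, with equality only for $m003$ and the figure-eight knot exterior $m004$. The others of volume at most $2.848$ are $m006$, $m007$, $m009$, $m010$, $m011$, $m015$, $m016$ and $m017$.
\end{thm}

The volumes of the last eight are $2.568\ldots$ (twice), $2.666\ldots$ (twice), $2.781\ldots$ (for $m011$) and $2.828\ldots$ (three times). The only finite slope of $m004$ is the meridian \cite{thurston}.

\section{The polynomial $P(x,y)$}\label{sectP}

\paragraph{\bf Curves of characters.}
Let $\chi_0$ be the character of a lift to $SL_2(\C)$ of the holonomy of $M$, and let $X_0$ be a component of the character variety containing $\chi_0$. The components are permuted by field automorphisms of $\C$ and by multiplication with \emph{sign characters} $\pi_1M\to\{\pm1\}$. Let $X$ be the union of the components in the orbit of $X_0$.

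A \emph{place} of a curve is a point on the smooth projective model of one of its components. We identify $H_1(\partial M)$ with a peripheral subgroup and put $f_\gamma=(\tr\gamma)^2-4$. The next theorem is usually stated for $X_0$, and it passes to $X$ by symmetry.

\begin{thm}\label{thmcgls}\leavevmode
\begin{itemize}
\item[a.] \cite[Proposition~1.1.1]{cgls} Each component of $X$ is a curve on which $\tr\gamma$ is non-constant for every non-zero $\gamma\in H_1(\partial M)$.
\item[b.] \cite[Section~1.3]{cgls}, \cite[Section~5]{ccgls} If some peripheral trace has a pole at a place, then exactly one slope has finite trace there. It is a boundary slope, and its eigenvalues at that place are roots of unity.
\item[c.] \cite[Theorem~2.0.3]{cgls} If two finite slopes are at distance at least $2$, neither is a boundary slope.
\item[d.] \cite[Propositions~1.5.2 and~1.6.1]{cgls} Let $\alpha$ be a finite slope which is not a boundary slope. Suppose $f_\alpha$ vanishes at a place, and to higher order than $f_\delta$ for some $\delta\neq0$. Then the place lies over the character of a representation $\rho$ with $\rho(\alpha)=\pm I$ and with non-cyclic image in $PSL_2(\C)$.
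\end{itemize}
\end{thm}

Choose a common eigenvector for the peripheral subgroup. If $\gamma$ has eigenvalue $\lambda$ on it, put $s(\gamma)=\lambda-\lambda^{-1}$, so that $s(\gamma)^2=f_\gamma$. The other eigenvector changes the sign of every $s(\gamma)$, so ratios $s(\gamma)/s(\delta)$ are rational functions on $X$.

\medskip
\paragraph{\bf Characters of a finite filling.}
Let $\alpha$ be a finite slope which is not a boundary slope, and let $\{\alpha,\delta\}$ be a basis of $H_1(\partial M)$. An \emph{$\alpha$-character} is a point of $X$ given by an irreducible $\rho$ with $\rho(\alpha)=\pm I$ and $\rho(\delta)\neq\pm I$. Such a $\rho$ has finite image, so its character is real. The next two lemmas are a version of the local analysis in \cite{bz1}; we prove the form we need.

\begin{lem}\label{lemlocal}
An $\alpha$-character is a smooth point of the character variety, and $s(\alpha)$ is a local coordinate there. Every place at which $f_\alpha$ vanishes, and to higher order than $f_\delta$, lies over an $\alpha$-character.
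\end{lem}

\begin{proof}
Let $\rho$ be irreducible with $\rho(\alpha)=\pm I$. A cocycle $c\in Z^1(\pi_1M;\operatorname{Ad}\rho)$ with $c(\alpha)=0$ factors through the finite group $\pi_1M(\alpha)$, so it is a coboundary. Hence $c\mapsto c(\alpha)$ embeds $H^1(\pi_1M;\operatorname{Ad}\rho)$ in $\mathfrak{sl}_2$. Since $\alpha$ and $\delta$ commute, $c(\alpha)$ is fixed by $\operatorname{Ad}\rho(\delta)$.

If $\rho(\delta)\neq\pm I$, we may take it to be diagonal, and then $c(\alpha)$ is diagonal. The Zariski tangent space at an irreducible character embeds in $H^1$. It is therefore a line, on which the eigenvalue of $\alpha$ has non-zero derivative. This proves the first claim.

For the second, take $\rho$ from Theorem~\ref{thmcgls}d. Its image is finite and non-cyclic, so it is irreducible. Suppose $\rho(\delta)=\pm I$. Lift a parametrization of the place to an analytic arc $\rho_t$ with $\rho_0=\rho$, and conjugate the arc so that $\rho_t\equiv\rho$ modulo $t^k$ with $k$ maximal. The coefficient of $t^k$ is then a cocycle $c$ which is not a coboundary, so $c(\alpha)\neq0$. Thus $S_t(\gamma)=\rho_t(\gamma)-\rho_t(\gamma)^{-1}$ vanishes to order exactly $k$ for $\gamma=\alpha$, and to order at least $k$ for $\gamma=\delta$. But $S_t(\alpha)=\big(s(\alpha)/s(\delta)\big)S_t(\delta)$, and the ratio tends to $0$. This is a contradiction.
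\end{proof}

By duality, the restrictions of the sign characters to $\partial M$ form a group of order 2. Let $\eps\colon H_1(\partial M)\to\{\pm1\}$ be its non-trivial element.

\begin{lem}\label{lemlist}\leavevmode
\begin{itemize}
\item[a.] Suppose $\eps(\alpha)=-1$. Up to sign characters, there is at most one $\alpha$-character, unless $M(\alpha)$ is icosahedral and there are two Galois conjugate ones. At each of them, $\tr\delta$ is $0$, $\pm1$ or $(\pm1\pm\sqrt5)/2$.
\item[b.] Suppose $\eps(\alpha)=1$. Then either $\tr\delta=0$ at every $\alpha$-character, or there are two $\alpha$-characters with $\tr\delta=\sqrt2,-\sqrt2$ and equal $\tr\alpha$, and at most one other, which has $\tr\delta=0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\chi$ be an $\alpha$-character with dihedral image in $PSL_2(\C)$. A cyclic subgroup of index 2 in the image defines a sign character $e$ with $e\chi=\chi$ and $e(\alpha)=1$. If $e(\delta)=1$, then $e$ preserves the local coordinate at $\chi$, so it fixes the component through $\chi$ pointwise. Every $g$ with $e(g)=-1$ then has trace $0$ on that component, and so on $X_0$. This is false at $\chi_0$. Therefore $e(\delta)=-1$, which gives $\tr\delta=0$ and $\eps(\alpha)=1$.

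Now use Lemma~\ref{lemgroups}. Elements of order $2,3,4,5$ in $PSL_2(\C)$ have traces $0$, $\pm1$, $\pm\sqrt2$, $(\pm1\pm\sqrt5)/2$. If $M(\alpha)$ is tetrahedral or icosahedral, it has no non-trivial sign character, so $\eps(\alpha)=-1$. If it is octahedral, it has exactly one, the sign $e$ of a permutation. Then $\eps(\alpha)=1$ exactly when $\delta$ maps to an odd permutation. This proves (a).

In the octahedral case of (b), $e$ is the only non-trivial sign character of $\pi_1M$. So the representation onto $S_4$ gives at most two characters $\chi$ and $e\chi$, and the one onto $S_3$ gives at most one. The odd permutation $\delta$ has order 2 or 4, and (b) follows.
\end{proof}

\paragraph{\bf Calculating $P$ from a finite filling.}
Given a basis $\gamma_1,\gamma_2$ of $H_1(\partial M)$, put
\[
\delta=\gamma_1-\gamma_2,\qquad \alpha_1=\gamma_1+\delta,\qquad \alpha_2=\gamma_2-\delta.
\]
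The class $\delta$ forms a basis with each of the other four. Any two slopes at distance 3 can be oriented to agree modulo 3, and are then $\alpha_1,\alpha_2$ for some basis. Likewise, any two slopes at distance 2 are $\alpha_1,\gamma_2$ for some basis.

Let $u,v$ be the eigenvalues of $\gamma_1,\gamma_2$ on a common eigenvector, and define
\[
x=\frac{s(\gamma_1)}{s(\delta)},\qquad y=\frac{s(\gamma_2)}{s(\delta)}.
\]
Direct calculation gives
\begin{gather}
xv-yu=1=x/v-y/u,\label{eqlinear}\\
xy\tr\delta=x^2+y^2-1,\quad y\tr\gamma_1=x^2-y^2-1,\quad x\tr\gamma_2=x^2-y^2+1,\label{eqtraces}\\
\frac{s(\alpha_1)}{s(\delta)}=\frac{x^2-1}{y},\qquad \frac{s(\alpha_2)}{s(\delta)}=\frac{y^2-1}{x}.\label{eqptolemy}
\end{gather}
Changing the sign of $u$ changes the sign of $y$ alone, and changing the sign of $v$ changes the sign of $x$ alone.

Let $C\subset\C^2$ be the closure of the image of $X$ under $(x,y)$. It is defined over $\Q$. When it is a curve, let $P\in\Q[x,y]$ be its squarefree equation, and put
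\[
H=\deg_yP,\qquad L=\deg_xP.
\]
Neither $x$ nor $y$ divides $P$, by Theorem~\ref{thmcgls}a.

\begin{prop}\label{propP}
Suppose $\alpha_1$ is finite and is not a boundary slope.
\begin{itemize}
\item[a.] The function $x$ is non-constant on each component of $X$, and the coefficient of $y^H$ in $P$ is a monomial.
\item[b.] At a place where $x$ or $y$ is $0$ or $\infty$, any monomial $x^iy^j$ of order zero has a root of unity as its value. Hence the edge polynomials of $P$ have only roots of unity as roots, and we may scale $P$ to have coefficients $\pm1$ at the vertices of its Newton polygon.
\item[c.] At a place of $C$ with $x^2=1$, either $\ord(x^2-1)\leq\ord y$, or the place is the image of an $\alpha_1$-character. In the second case $\ord(x^2-1)=\ord y+1$, and $(x,y)=-\frac12(\tr\alpha_1)\,(1,\tr\delta)$.
\end{itemize}
\end{prop}

We call the images of $\alpha_1$-characters \emph{special} places.

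\begin{proof}
(a) We claim that $x$ is $0$ or $\infty$ at every pole of $\tr\gamma_2$. Otherwise $s(\gamma_1)$ and $s(\delta)$ have poles of equal order there, so $\ord u=\pm\ord(u/v)$. Since $\ord v\neq0$, the eigenvalue $u^2/v$ of $\alpha_1$ has order zero. This makes $\alpha_1$ a boundary slope, and the claim follows. As $\tr\gamma_2$ has a pole on each component, $x$ is non-constant. A non-zero root of the coefficient of $y^H$ would give a place with $y=\infty$ and $x\neq0,\infty$. By \eqref{eqtraces}, $\tr\gamma_2$ would have a pole there, contrary to the claim.

(b) First suppose $u,v$ are finite and non-zero at the place. By \eqref{eqlinear}, if $x=0$ then $y=\pm1$; if $y=0$ then $x=\pm1$; and if either is infinite then $x/y=\pm1$. Otherwise there is a boundary slope as in Theorem~\ref{thmcgls}b. If it is $\gamma_1$, $\gamma_2$ or $\delta$, then \eqref{eqlinear} gives $y=-u^{\pm1}$, $x=v^{\pm1}$ or $x/y=(u/v)^{\pm1}$ at the place, respectively, and this is a root of unity. If it is none of the three, then $x$ and $y$ are asymptotic, up to sign, to monomials in $u,v$. A monomial of order zero in $u,v$ is a power of the eigenvalue of the boundary slope.

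By the Newton--Puiseux theorem, every root of an edge polynomial is a value of this kind. The coefficients at adjacent vertices are then rational numbers whose ratio is a root of unity.

(c) Here $y$ is finite by (a), and so is $\tr\gamma_2$. Suppose $Q=(x^2-1)/y$ vanishes. Then $\tr\gamma_1=Q-y$ is finite, so all peripheral traces are finite. By \eqref{eqptolemy}, $f_{\alpha_1}=Q^2f_\delta$ vanishes to higher order than $f_\delta$ at any place of $X$ above the given one. By Lemma~\ref{lemlocal}, that place is an $\alpha_1$-character. At an $\alpha_1$-character $Q$ is a local coordinate, so it also has order 1 on $C$. The values of $x$ and $y$ follow from $u^2/v=\pm1$.
\end{proof}

\begin{cor}\label{corline}
Suppose in addition that $\eps(\alpha_1)=-1$. Let $a$ be the multiplicity of $1$ as a root of $P(x,0)$. Then $P(1,y)=\pm y^tg(y)$, where either
\[
t\leq a\quad\text{and}\quad g\in\{1,\ y\pm1,\ y^2\pm y-1,\ (y\pm1)^2\},
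\]
or $g=1$ and $t\leq\min(2a,a+2)$. In particular, $H\leq a+2$.
\end{cor}

\begin{proof}
Up to sign, $P(1,y)$ is monic of degree $H$. The multiplicity of a root $y_0$ is the sum of $\ord(x-1)$ over the places centered at $(1,y_0)$. Similarly, $a$ is the sum of $\ord y$ over the places centered at $(1,0)$.

A sign character which is trivial on $\partial M$ does not move a special place, and any other one changes the sign of $x$ there. So by Lemma~\ref{lemlist}a there are at most two special places with $x=1$. If there is one, its $y$-coordinate is rational. If there are two, their $y$-coordinates are Galois conjugate. When these coordinates are non-zero, Proposition~\ref{propP}c gives the first alternative. When they are zero, each special place contributes at least 1 to $a$, and we get the second.
\end{proof}

The proposition and its corollary hold for $\alpha_2$ with the roles of $x$ and $y$ exchanged, up to signs.

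\medskip
\paragraph{\bf Calculating the volume from $P$.}
For non-zero functions $f,g$, put
\[
\eta(f,g)=\log|f|\,d\arg g-\log|g|\,d\arg f.
\]
This form is antisymmetric, turns products into sums, and vanishes if $f$ or $g$ is a constant of modulus 1. The Bloch--Wigner dilogarithm $D$ is continuous on the Riemann sphere, with $dD(\zeta)=\eta(\zeta,1-\zeta)$ and $D(\bar\zeta)=-D(\zeta)$. It is the signed volume of the ideal tetrahedron of shape $\zeta$, so $|D|\leq v_3$, with equality only at $e^{\pm i\pi/3}$.

\begin{thm}[Hodgson; see {\cite[Section~4]{ccgls}}, {\cite[Section~2]{dunfield}}, \cite{francaviglia}]\label{thmvol}
For a suitable orientation, the volume of a representation defines a function $V$ on $X_0$ with $dV=2\eta(u,v)$ away from finitely many points. It extends continuously to all places, and $V(\chi_0)=\pm\vol(M)$. Complex conjugation of a representation reverses the sign of its volume.
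\end{thm}

Normalizations vary in the literature. Ours is fixed by the Schl\"afli formula $dV=-\frac12\ell\,d\theta$, where $\ell=2\log|v|$ and $\theta=2\arg u$.

Put $q=xy$ and $z=x/y$, and let $B$ be the smooth projective model of the image of $X_0$ under $(q,z)$.

\begin{prop}\label{propvol}
In the setting of Proposition~\ref{propP}, suppose $X$ contains an $\alpha$-character for some finite slope $\alpha$. Put
\[
W=V+D(xv)+D(x/v).
\]
\begin{itemize}
\item[a.] $X_0$ is invariant under complex conjugation, which changes the signs of $V$ and $W$. Moreover $dW=2\eta(x,y)=\eta(z,q)$.
\item[b.] $V$ and $W$ descend to $B$ and vanish at its real points.
\item[c.] At $\chi_0$ there is a non-real number $\tau$ with $x=\pm\tau$, $y=\pm(1-\tau)$ and
\[
\vol(M)=|2D(\tau)-W(\chi_0)|.
\]
\end{itemize}
\end{prop}

\begin{proof}
(a) By symmetry, $X_0$ itself contains an $\alpha$-character. This is a real, smooth point of the character variety, so $X_0$ equals its conjugate. The formula for $W$ is unchanged by $v\mapsto1/v$, so $W$ is a function on the places of $X_0$. By \eqref{eqlinear},
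\[
d\big(D(xv)+D(x/v)\big)=\eta(xv,yu)+\eta(x/v,y/u)=2\eta(x,y)-2\eta(u,v).
\]

(b) The pair $(q,z)$ determines $(x,y)$ up to a common sign. By \eqref{eqtraces} it determines $(u,v)$ up to signs and simultaneous inversion. So $dV$ and $dW$ are pulled back from $B$. Each of $V,W$ therefore differs by a constant from the pullback of its average over the fibers, and descends. It vanishes at real points because it is odd under conjugation.

(c) At $\chi_0$ we have $u,v=\pm1$. The identity $S_t(\gamma_1)=xS_t(\delta)$, in the notation of Lemma~\ref{lemlocal}, shows that $\tau=xv$ is the ratio of the translations by which $\gamma_1$ and $\delta$ act on a horosphere. This ratio is not real. The rest follows from \eqref{eqlinear} and the definition of $W$.
\end{proof}

The substitutions $(x,y)\mapsto(\pm x,\pm y)$ come from changing the signs of $u$ and $v$, so they do not affect $V$, $W$ or $\tau$. We will use them freely to normalize $P$.

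\begin{ex}\label{exm011}
Suppose $C$ is the curve $x^2y^2=1+x$. Then $dW=\eta(x,y^2)=\eta(x,1+x)$, and so $W=D(-x)$, since both functions are odd. If $\tau=-x$ at $\chi_0$, then $\vol(M)=|D(\tau)|\leq v_3$, which is impossible. Hence $\tau=x$ and
\[
\tau^2(1-\tau)^2=1+\tau.
\]
This quartic has two real roots and the pair $0.2934\pm1.0014i$. For the root in the upper half-plane, $D(\tau)=0.9917\ldots$ and $D(-\tau)=-0.7983\ldots$. Therefore
\[
\vol(M)=2D(\tau)-D(-\tau)=2.781\ldots,
\]
and $M=m011$ by Theorem~\ref{thmsmall}.
\end{ex}

\section{$P(x,y)$ as a finite filling obstruction}\label{sectresults}

Two kinds of curve will appear repeatedly, so we treat them first.

\begin{lem}\label{lemsimple}
Suppose $M$ has at least two finite slopes and Proposition~\ref{propvol} applies.
\begin{itemize}
\item[a.] If a non-trivial monomial $x^iy^j$ is constant on a component of $C$, then $M=m003$.
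\item[b.] No component of $C$ is a conic $x^2\pm xy=1$ or $y^2\pm xy=1$.
\end{itemize}
\end{lem}

\begin{proof}
Both kinds of curve are preserved by field automorphisms and sign changes, so we may assume the component is the image of $X_0$.

In (a), the constant is a root of unity by Proposition~\ref{propP}b. Hence $\eta(x,y)=0$ and $W=0$. This gives $\vol(M)\leq2v_3$. By Theorem~\ref{thmsmall}, $M$ is $m003$ or $m004$, and $m004$ has only one finite slope.

In (b), substitute $y=\pm x\pm1$ into $x^2\pm xy=1$. The result is $x=\pm1$ or $2x^2\pm x-1=0$, so $\tau$ would be real. The other conic is symmetric.
\end{proof}

The proof of Theorem~\ref{thmtwo} shows the method in its simplest form.

\begin{proof}[Proof of Theorem~\ref{thmtwo}]
Take $\alpha=\alpha_1$, with $\gamma_2$ the cyclic slope. Neither is a boundary slope. Suppose some place has $y=0$ and $x\neq0,\infty$. Then $\tr\gamma_2$ is finite there by \eqref{eqtraces}, so all peripheral traces are finite. Thus $f_{\gamma_2}=y^2f_\delta$ vanishes to higher order than $f_\delta$. Theorem~\ref{thmcgls}d then gives a non-cyclic quotient of $\pi_1M(\gamma_2)$, which is absurd.

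It follows that $P(x,0)$ is a monomial, and that every place with $x=\pm1$ is special with $\tr\delta\neq0$. Both values of $x$ occur, so Lemma~\ref{lemlist}b rules out $\eps(\alpha_1)=1$. If $M(\alpha_1)$ is not icosahedral, Lemma~\ref{lemlist}a leaves just one place with $x=1$, and $x-1$ has order 1 there. So $H=1$ and $P$ is a binomial. Lemma~\ref{lemsimple}a gives $M=m003$.
\end{proof}

To rule out the curves of positive genus below, we integrate $dV$ or $dW$ between real points of $B$. Put $T=\tr\delta$ and
\[
F_\pm=(x\pm y)^2=1+(T\pm2)q,\qquad\text{so that}\qquad \Big(\frac{z+1}{z-1}\Big)^2=\frac{F_+}{F_-}.
\]

\begin{lem}\label{lemarcs}
When Proposition~\ref{propvol} applies, neither of the following can occur.
\begin{itemize}
\item[a.] The map $q\colon B\to\mathbb{P}^1$ has degree $2$ and branches over real numbers $q_0,q_1$ of the same sign. Between them $z$ is non-real, with argument $\theta\in(0,\pi)$ tending to $\theta_0$ and $\theta_1\in\{0,\pi\}$. Either $\theta_0=\theta_1$, or $\big|\log|q|\big|$ increases from $q_0$ to $q_1$.
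\item[b.] On $B$, the function $q$ is a real polynomial in $T$, and one of the polynomials $F_\pm(T)$ is negative between two simple roots in $(-2,2)$.
\end{itemize}
\end{lem}

\begin{proof}
In each case the interval lifts to an arc in $B$ whose ends are branch points over real values. The ends are therefore real points, where $V=W=0$.

(a) On the arc, $dW=-\log|q|\,d\theta$. Integration by parts gives
\[
0=\int\log|q|\,d\theta=(\theta_1-\theta_0)\log|q_0|+\int_{q_0}^{q_1}(\theta_1-\theta)\,d\log|q|.
\]
The last integral is non-zero, and the term before it is zero or has the same sign.

(b) Since $(2-T)F_++(2+T)F_-=4$, the other polynomial is positive on the closed interval. So the double cover $T\colon B\to\mathbb{P}^1$ does branch at the ends, and $z$ is non-real between them. Also $q\neq0$ there, so $x,y,u,v$ are finite and non-zero. Write $u/v=e^{i\phi}$, with $\phi$ real and monotone along the arc. Then $dV=-2\log|v|\,d\phi$. If $|v|=1$ at an interior point, then $|u|=1$ and $z=s(\gamma_1)/s(\gamma_2)$ is real there. So $|v|\neq1$, and $V$ is strictly monotone along the arc. This is a contradiction.
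\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmmain}]
Section~\ref{sectexamples} provides two distinct manifolds with finite slopes at distance 3. It suffices to show that any such $M$ is $m003$ or $m011$.

Let the slopes be $\alpha_1,\alpha_2$. Neither is a boundary slope, so Proposition~\ref{propP} applies to both. In particular, the leading coefficients of $P$ in $x$ and in $y$ are monomials. If $X$ had no $\alpha_1$-character and no $\alpha_2$-character, counting the zeros of $x^2-1$ and $y^2-1$ with Proposition~\ref{propP}c would give $2H\leq L$ and $2L\leq H$. So Proposition~\ref{propvol} applies as well.

Let $a$ and $b$ be the multiplicities of $1$ as a root of $P(x,0)$ and $P(0,y)$. Modulo 2 we have $\alpha_1\equiv\gamma_2$ and $\alpha_2\equiv\gamma_1$. Since $\eps$ is non-trivial, we may assume $\eps(\alpha_2)=-1$. Corollary~\ref{corline} then describes $P(x,1)$ and gives
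\[
L\leq b+2.
\]

\medskip\noindent
{\bf Case $\eps(\alpha_1)=1$.} Here $C$ is invariant under $y\mapsto-y$, so $P$ is even in $y$. Write $H=2h$. Then $b\leq h$ and $L\leq h+2$. We first show that $h=1$, using the two alternatives of Lemma~\ref{lemlist}b.

If the traces $\pm\sqrt2$ occur, there are at most three special places. Counting zeros of $x^2-1$ gives $4h\leq L+3\leq h+5$, so $h=1$.

Otherwise every place with $x=\pm1$ has $y=0$ and $\ord(x^2-1)\leq2\ord y$. Then $P(\pm1,y)=\pm y^{2h}$, and $(x^2-1)^h$ divides $P(x,0)$. Thus $2h\leq L\leq b+2\leq h+2$. If $h=2$, then $L=4$ and $b=2$. The conditions on $P(x,0)$, $P(0,y)$, $P(\pm1,y)$ and the leading coefficients force
\[
P=(x^2+y^2-1)^2+kx(x^2-1)y^2.
\]
By Corollary~\ref{corline}, $P(x,1)=x^4+kx^3-kx$ is divisible by $x^2$. So $k=0$ and $P$ is not squarefree. Hence $h=1$ here too.

The curve is therefore $y^2=R(x)$ for a Laurent polynomial $R$. Its extreme coefficients are $\pm1$, its non-zero roots are roots of unity, and $R(\infty)$ is $0$ or $\infty$. After possibly changing the sign of $x$, we have $R(-1)=0$ and $R(1)\in\{0,2\}$. The degree of $R$ as a rational map is $L\leq3$. If $L=3$, then $b=1$, which means $R(0)=1$. This leaves the following possibilities.
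\begin{itemize}
\item $R=\pm(1-x^2)$. Then $\tr\delta$ or $\tr\gamma_1$ vanishes identically by \eqref{eqtraces}, contradicting Theorem~\ref{thmcgls}a.
\item $R=1+x^3$. Then $P(x,1)=\pm x^3$ and $b=1$, contradicting Corollary~\ref{corline}.
\item $R=(1-x^2)(1\pm x)$, $1+x$ or $x(1+x)$. Then the equations $R(x)=(1+x)^2$ and $R(x)=(1-x)^2$ have only real solutions, contradicting Proposition~\ref{propvol}c.
\item $R=\pm(1-x^2)/x$. Then $W=D(x)+D(-x)$, so $\vol(M)=|D(\tau)-D(-\tau)|<2v_3$. This contradicts Theorem~\ref{thmsmall}.
\item $R=(1+x)/x^2$. Then $M=m011$ by Example~\ref{exm011}.
\end{itemize}

\medskip\noindent
{\bf Case $\eps(\alpha_1)=-1$.} We show that $M=m003$. Now $C$ is invariant under $(x,y)\mapsto(-x,-y)$, so all terms of $P$ have total degree of the same parity. This gives $L\geq2a$ and $H\geq2b$. Corollary~\ref{corline} applies to both slopes, and hence
\[
2a\leq L\leq b+2,\qquad 2b\leq H\leq a+2.
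\]
By symmetry we may take $a\geq b$. Then $(a,b)$ is $(0,0)$, $(1,0)$, $(1,1)$ or $(2,2)$.

\medskip\noindent
{$\bf (a,b)=(0,0)$:} Here $L,H\leq2$, and $P(1,0)=\pm1$ by Corollary~\ref{corline}. So $P(x,0)$ is not $\pm x^2\pm1$, and it must be a monomial. The same holds for $P(0,y)$. The Newton polygon thus meets each side of $[0,L]\times[0,H]$ in one point. By parity, either it is a segment, or
\[
P=c_1x+c_2y+c_3x^2y+c_4xy^2,\qquad c_i=\pm1.
\]
In the second case the middle coefficient of $P(1,y)$ is even, so $P(1,y)=\pm(y\pm1)^2$. Then $c_4=c_1$, $c_3=c_2$ and $P=(c_1x+c_2y)(1+c_1c_2xy)$. In both cases Lemma~\ref{lemsimple}a gives $M=m003$.

\medskip\noindent
{$\bf (a,b)=(1,0)$:} Here $L=2$, $H\leq3$ and $P(x,0)=x^2-1$. As before, $P(0,y)$ is a monomial. Hence $P=x^2-1+kxy+cxy^3$. By Corollary~\ref{corline}, $P(1,y)=ky+cy^3$ forces $c=0$ and $k=\pm1$. This contradicts Lemma~\ref{lemsimple}b.

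\medskip\noindent
{$\bf (a,b)=(1,1)$:} Here $L,H\leq3$. If the terms have odd degree, then after sign changes
\[
P=x^3+m_1x^2y+m_2xy^2+y^3-x-y.
\]
The cubic part is an edge polynomial, so it is a product of cyclotomic polynomials and $m_1=m_2$. Then $x+y$ divides $P$, and $M=m003$.

If the terms have even degree, then
\[
P=x^2+y^2-1+xy(k+mxy+c_1x^2+c_2y^2+c_3x^2y^2),
\]
\begin{align*}
P(1,y)&=y\big((c_2+c_3)y^2+(m+1)y+k+c_1\big),\\
P(x,1)&=x\big((c_1+c_3)x^2+(m+1)x+k+c_2\big).
\end{align*}
Whenever one of the factors in large parentheses has degree 2, it is, up to sign, one of the four quadratics in Corollary~\ref{corline}. Changing the sign of $x$ changes the signs of $k$ and the $c_i$. There are four possibilities.
\begin{itemize}
\item $c_3\neq0$. The leading coefficients are monomials, so $c_1=c_2=0$. We may take $c_3=1$. Then $(k,m)$ is $(-1,0)$, $(-1,-2)$, $(1,1)$ or $(1,-3)$. These are the first four curves of Table~\ref{tablearcs}.

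\item $c_3=0$ and $c_1c_2\neq0$. We may take $c_1=1$, and $x^2+mxy+c_2y^2$ is an edge polynomial. If $c_2=-1$, then $m=0$ and $k=0$, so
\[
P=-(x^2+xy-1)(y^2-xy-1).
\]
If $c_2=1$, then $|m|\leq2$, so $(k,m)$ is $(-2,-2)$, $(0,1)$ or $(-2,0)$. The first two give
\[
-(x^2-xy-1)(y^2-xy-1)\quad\text{and}\quad(1+xy)(x^2+xy+y^2-1).
\]
Lemma~\ref{lemsimple} disposes of all three products. The pair $(-2,0)$ gives the last curve of Table~\ref{tablearcs}.

\item $c_3=0$ and exactly one of $c_1,c_2$ is non-zero. By symmetry take $c_1=1$ and $c_2=0$. The coefficient $1+mx^2$ of $y^2$ is a monomial, so $m=0$, and then $k=-1$. The curve $B$ is
\[
q(1+q)z^2-(1+q)z+q=0,
\]
with discriminant $(1+q)(1+q-4q^2)$. The discriminant is negative between its simple roots $q_0=-1$ and $q_1=(1-\sqrt{17})/8$, and $z=1/(2q_1)<0$ at $q_1$. This contradicts Lemma~\ref{lemarcs}a.

\item All $c_i=0$. Then $m=0$ as above, and $\tr\delta=-k$ is constant, which is impossible.
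\end{itemize}
For each curve in Table~\ref{tablearcs}, $F_+F_-$ has zeros of odd order at $q_0$ and $q_1$ and is negative between them. Since $z=1$ at a zero of $F_-$ and $z=-1$ at a zero of $F_+$, Lemma~\ref{lemarcs}a excludes all five.

\begin{table}[ht]
\[
\begin{array}{c|cc|rr|cc}
(k,m) & F_- & F_+ & q_0 & q_1 & \theta_0 & \theta_1\\ \hline
(-1,0) & 1-q-q^3 & 1+3q-q^3 & -0.35 & -1.53 & \pi & \pi\\
(-1,-2) & 1-q+2q^2-q^3 & 1+3q+2q^2-q^3 & 1.75 & 3.08 & 0 & \pi\\
(1,1) & 1-3q-q^2-q^3 & (1-q)(1+q)^2 & 1 & 0.30 & \pi & 0\\
(1,-3) & (1-q)^3 & 1+q+3q^2-q^3 & 1 & 3.38 & 0 & \pi\\[3pt]
(-2,0) & \dfrac{1-2q^2}{1+q} & \dfrac{1+4q+2q^2}{1+q} & -0.71 & -0.29 & 0 & \pi
\end{array}
\]
\caption{The remaining curves with $(a,b)=(1,1)$. The entries $q_0=1$ are exact; the other roots are rounded.}\label{tablearcs}
\end{table}

\medskip\noindent
{$\bf (a,b)=(2,2)$:} Here $L=H=4$, $P(x,0)=(x^2-1)^2$ and $P(0,y)=(y^2-1)^2$. Hence
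\[
P=(x^2+y^2-1)^2+xy(k+mxy+c_1x^2+c_2y^2+c_3x^2y^2).
\]
By Corollary~\ref{corline}, $y^2$ divides $P(1,y)$ and $x^2$ divides $P(x,1)$. So $c_1=c_2=-k$; call this number $c$. Dividing $P$ by $q^2$ gives
\[
T^2+cT+m+c_3q=0.
\]
Since $T$ is non-constant, $c_3\neq0$, and we may take $c_3=1$. Then $P(1,y)/y^2=y^2+(c+1)y+m$ is $y^2\pm y-1$, $(y\pm1)^2$ or $y^2$. Four of the five resulting curves contradict Lemma~\ref{lemarcs}b:
\[
\begin{array}{c|l|c}
(m,c) & \text{polynomial} & \text{negative between the simple roots}\\ \hline
(-1,0) & F_-=-T^3+2T^2+T-1 & -0.80,\ \ 0.55\\
(-1,-2) & F_-=-T^3+4T^2-3T-1 & -0.25,\ \ 1.45\\
(1,-3) & F_+=-T^3+T^2+5T-1 & -1.90,\ \ 0.19\\
(0,-1) & F_+=-T^3-T^2+2T+1 & -1.80,\ -0.45
\end{array}
\]

The fifth is $(m,c)=(1,1)$, where $(x+y)^2=-(T+1)^3$. Consider a place of $C$ centered at $(1,-1)$. There $T=-1$, so $\ord(T+1)\geq2$ and $\ord(x+y)\geq3$. Also $(x-y)^2=F_-(T)$ with $F_-(-1)=4$, so $\ord(x-y-2)\geq2$. It follows that $\ord(x-1)\geq2$ although $y\neq0$. This contradicts Proposition~\ref{propP}c and completes the proof.
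\end{proof}

\section{Conjectures}\label{sectconj}

We have not classified all pairs of finite slopes at distance 2. For a cyclic slope and an icosahedral one, the proof of Theorem~\ref{thmtwo} shows that either $M=m003$ or
\[
P=x^iy^2+A(x)\,y\pm x^j
\]
for some polynomial $A$. It does not bound the degree of $A$, because there is no second slope to control $y^2-1$. Such pairs do occur, for instance on $m011$ and on the $(-2,3,7)$ pretzel knot, but we expect them to be sporadic.

\begin{conj}
Only finitely many hyperbolic knot manifolds have two finite slopes at distance $2$. In particular, only finitely many have more than three finite slopes.
\end{conj}

On the evidence of his census, Dunfield has proposed a list of the manifolds with many non-cyclic finite fillings.

\begin{conj}[Dunfield \cite{census}]
The only hyperbolic knot manifolds with three finite, non-cyclic slopes are $m011$, $s757$, $v2702$ and $v2797$.
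\end{conj}

Theorem~\ref{thmmain} and Table~\ref{tableex} prove this when two of the three slopes are at distance 3.

\end{document}
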